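\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=27mm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pH}{{}^{\mathrm{p}}H}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}

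\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\newtheorem{cons}[subsection]{Construction}

\begin{document}

\title{Cohomology jump loci of isocrystals of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety in positive characteristic which maps to an abelian variety $A$. We prove that the rank one isocrystals on $A$ at which the twisted crystalline cohomology of $X$ jumps form a finite union of torsion cosets cut out by abelian subvarieties, and that these are the same cosets as in $\ell$-adic cohomology. This is the crystalline form of the Beauville--Catanese conjecture. The proof combines the convolution of arithmetic $\mathscr{D}$-modules with the action of Frobenius on a rigid analytic group of isocrystals.
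\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study how the crystalline cohomology of a smooth projective variety changes when it is twisted by an isocrystal of rank one. The answer is given by the following structure theorem.

\begin{theo}[Theorem \ref{main:t}]\label{i-main:t}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $f:X\to A$ be a morphism from a smooth connected projective variety to an abelian variety over $k$. For all $i$ and $m$ there are finitely many abelian subvarieties $B_j\subseteq A$ and characters of finite order $\chi_j$ of $\pi_1(A)$ such that, for every rank one isocrystal $\cL$ on $A$,
$$\dim H^i(X,f^*\cL)\geq m\quad\Longleftrightarrow\quad \cL|_{B_j}\simeq \cL_{\chi_j}|_{B_j}\ \text{ for some } j.$$
The same equivalence, with the same $B_j$ and $\chi_j$, holds for rank one lisse $\Ql$-sheaves for every $\ell\neq p$.
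\end{theo}

Here $\cL$ need not be convergent or carry a Frobenius structure, and $X$ need not lift.

Over the complex numbers, a description of this kind was conjectured by Beauville and Catanese (see \cite{Bea92}). Green and Lazarsfeld showed that the jump loci in $\Pic^0$ are unions of translates of abelian subvarieties \cite{GL91}. Simpson showed that the translates are torsion, and also treated flat connections \cite{Sim93}; for $\mathscr D$-modules see \cite{Sch15}. In characteristic $p$, generic vanishing fails for coherent cohomology \cite{Fil18}, and the linearity results of Pink and Roessler \cite{PR04} require a lifting modulo $p^2$. In $\ell$-adic cohomology there are the vanishing theorem of Weissauer \cite{Wei16} and the quasi-linearity theorem of Esnault and Kerz \cite{EK21}, with recent developments in \cite{Li26} and \cite{RS26}. The $\ell$-adic half of Theorem \ref{i-main:t} follows fairly directly from Weissauer's work. The crystalline half has, to our knowledge, remained open.

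Two features separate it from the $\ell$-adic one. First, rank one isocrystals on $A$ depend on $2\dim A$ parameters, whereas $p$-adic characters of $\pi_1(A)$ depend on at most $\dim A$, and on none if $A$ is supersingular. Weights and companions are not available for most of these isocrystals. Second, Esnault and Kerz deduce linearity from stability under Frobenius, and for isocrystals this implication is false (Remark \ref{cone:r}). We therefore start from an infinitesimal statement, which only involves objects with a Frobenius structure.

\begin{prop}[Corollary \ref{reso:c}]\label{i-reso:p}
Suppose $k=\overline{\F}_p$. There are finitely many pairs $(B_j,\chi_j)$ with the following property. For a character $\chi$ of finite order and a class $w\in H^1_\crys(A,\Qp)$, the $i$-th cohomology of the complex $(H^*_\crys(X,f^*\cL_\chi),f^*w\cup -)$ has dimension at least $m$ if and only if $\chi|_{B_j}=\chi_j|_{B_j}$ and $w|_{B_j}=0$ for some $j$.
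\end{prop}

Proposition \ref{i-reso:p} rests on the group law of $A$. By the K\"unneth formula, complexes of this type turn convolution on $A$ into tensor product. This lets us run an argument of Kr\"amer and Weissauer \cite{KW15} for arithmetic $\mathscr D$-modules, once Weissauer's classification of sheaves of Euler characteristic zero has been carried over by companions.

To pass to Theorem \ref{i-main:t}, we show that the jump locus is described by these complexes near each character of finite order. We then show that every non-empty closed Frobenius-stable set of rank one isocrystals contains such a character. Over finite fields the method also allows coefficients, and it reaches the isocrystals on $X$ which do not come from an abelian variety.

\begin{theo}[Theorems \ref{finite:t} and \ref{all:t}]
Suppose that $f:X\to A$ is defined over a finite field, and consider isocrystals with coefficients in $\Qp$.
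\begin{enumerate}
\item For every $\iota$-pure $F$-isocrystal $\cM$ on $X$, the jump loci of $H^i(X,\cM\otimes f^*\cL)$ have the form described in Theorem \ref{i-main:t}.
\item Let $f$ be the Albanese morphism. There are finitely many characters of finite order $\rho_j$ of $\pi_1(X)$ and abelian subvarieties $B_j$ such that a rank one isocrystal $\cN$ on $X$ has $\dim H^i(X,\cN)\geq m$ if and only if some Frobenius pullback of $\cN$ is of the form $\cL_{\rho_j}\otimes f^*\cL$ with $\cL|_{B_j}$ trivial.
\end{enumerate}
\end{theo}

Finally, we obtain a generic vanishing theorem for crystalline cohomology.

\begin{coro}[Corollary \ref{gv:c}]
Put $n=\dim X$ and $\delta=\dim (X\times_AX)-n$. For $m\geq 1$ the subvarieties in Theorem \ref{i-main:t} satisfy $\dim B_j\geq |i-n|-\delta$. In particular, if $f$ is finite and $A$ is simple, then $H^i(X,f^*\cL)=0$ for all $i\neq n$, except for finitely many $\cL$, all of finite order.
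\end{coro}

\section*{Notation}

For a perfect field $k$ of characteristic $p$ put $W=W(k)$ and $K=W[1/p]$. By a \textit{$p$-adic ring} we mean a noetherian, $p$-adically complete ring without $p$-torsion. If $R$ is such a ring and $Y$ is smooth over $R/p$, crystals on $Y/R$ are taken with respect to the divided powers on $(p)$. On a smooth formal lifting of $Y$ they are the modules with a topologically quasi-nilpotent integrable connection \cite{BO78}. An \textit{isocrystal} on a smooth $k$-variety $Y$ is an object of the isogeny category of crystals of finite type on $(Y\otimes_k\cO_E/p)/\cO_E$, where $E\subseteq \overline K$ is a finite extension of $K$ which we enlarge freely.

For every prime $\ell$, including $p$, we fix an isomorphism $\iota:\Ql\simeq\mathbb{C}$, and we fix an embedding $\Qp\subseteq\overline K$. Weights are $\iota$-weights. The symbol $\pi_1$ denotes the geometric \'etale fundamental group. A \textit{finite character} of $Y$ is a continuous homomorphism $\chi:\pi_1(Y)\to\mathbb{C}^\times$. By \'etale descent it defines a lisse $\Ql$-sheaf and an invertible crystal, both written $\cL_\chi$.

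A \textit{system} on an abelian variety $A$ is a finite set $\cS$ of pairs $(B,\chi)$, where $B$ is an abelian subvariety of $A_{\bar k}$ and $\chi$ is a finite character of $A$. It is \textit{proper} if no $B$ is zero. A character, an isocrystal, or a twist in the sense of Definition \ref{twist:d} \textit{lies in} $\cS$ if its restriction to $B$ agrees with that of $\chi$ for some $(B,\chi)\in \cS$. We write $\varphi_B:A\to A/B$ for the quotient map. The sequence $0\to\pi_1(B)\to\pi_1(A)\to\pi_1(A/B)\to 0$ is exact and its terms are torsion-free.

\section{Convolution}

The goal of this section is Proposition \ref{i-reso:p}. We first check that a system is determined by its finite characters.

\begin{lemm}\label{system:l}
Let $D$ be a divisible group of finite characters of $A$ and suppose that every element of a coset $\chi D$ lies in $\cS$. Then there is $(B',\chi')\in\cS$ such that every element of $\chi D$ agrees with $\chi'$ on $B'$. Consequently, if the same finite characters lie in two systems, then so do the same characters, isocrystals and twists.
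\end{lemm}

\begin{proof}
When a group is covered by finitely many cosets of subgroups, one of the subgroups has finite index \cite{Neu54}. A divisible group has no proper subgroup of finite index, which gives the first claim. Now let $(B,\chi)$ belong to one of the two systems, and take for $D$ the group of finite characters of $A/B$. We find $(B',\chi')$ in the other system with $B'\subseteq B$ and $\chi|_{B'}=\chi'|_{B'}$. The second claim follows.
\end{proof}

\subsection{}\label{formalism:ss}
For the rest of the section, varieties are defined over $\F_q$, and $q$ is replaced by a power whenever convenient. Let $\ell$ be any prime. A \textit{complex} is a bounded constructible complex of Weil $\Ql$-sheaves if $\ell\neq p$. If $\ell=p$, it is a bounded holonomic complex of arithmetic $\mathscr D$-modules with Frobenius structure and coefficients in $\Qp$, in the sense of \cite{Abe18}. We use $\ell$-adic notation in both cases, so that for $\ell=p$ ``perverse'' refers to the holonomic $t$-structure. The word ``geometrically'' means after forgetting Frobenius, and ``simple'' means geometrically simple. We need the following results.

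\begin{enumerate}
\item[(a)] The six operations exist and satisfy the projection, K\"unneth and trace formulas (\cite{Abe18} for $\ell=p$).
\item[(b)] Proper direct images, external products and twists by finite characters preserve purity. If $\cK$ is pure of weight $a$, the simple constituents $\cP$ of $\pH^j(\cK)$ are pure of weight $a+j$, and $\cK$ is geometrically the direct sum of the $\cP[-j]$ (\cite[\S 5]{BBD82}, \cite[\S 4]{AC18}).
\item[(c)] Let $\ell=p$ and fix a prime $\ell'\neq p$. A simple pure perverse $\cP$ has a \textit{companion} $\cP'$, which is a simple $\ell'$-adic perverse sheaf of the same weight and with the same trace function. Indeed, $\cP$ is the intermediate extension of an overconvergent $F$-isocrystal on a smooth variety. This has a companion \cite[Thm.~4.2]{AE19}, and intermediate extension preserves compatibility \cite[\S 4.3]{AC18}. By the Chebotarev theorem \cite[Appendix]{Abe18}, the trace function determines $\cP$.
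\item[(d)] For $\ell=p$, on a smooth proper variety, the cohomology of a convergent $F$-isocrystal is its crystalline cohomology, compatibly with pullbacks and products (\cite{Laz23}, \cite{Ogu90}).
\end{enumerate}

If $\ell\neq p$ we put $\ell'=\ell$ and $\cP'=\cP$. Let $\cK$ be an $\ell$-adic and $\cK'$ an $\ell'$-adic complex on a proper variety, pure of the same weight and with the same trace function. Weights separate the degrees, so no cancellation occurs in the trace functions. Hence $\cK$ and $\cK'$ have the same Betti numbers. For the same reason, and by the $\ell'$-adic Chebotarev theorem, the constituents of $\pH^j(\cK')$ are the companions of those of $\pH^j(\cK)$.

\medskip

Let $A$ be an abelian variety of dimension $g$, and write $e(\cK)$ for the Euler characteristic of a complex on $A$. For $\ell\neq p$, recall that $e(\cK\otimes\cL_t)=e(\cK)$ for every continuous character $t$. Recall also that the Betti numbers of $\cK\otimes\cL_t$ are upper semicontinuous on the irreducible space of characters of the pro-$\ell$ quotient of $\pi_1(A)$ (see \cite{Wei16} or \cite{EK21}).

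\begin{theo}[{\cite[Thms.~2 and 3, Lem.~6]{Wei16}}]\label{weissauer:t}
Let $\ell\neq p$ and let $\cP$ be a simple perverse sheaf on $A$.
\begin{enumerate}
\item For $t$ outside a proper closed subset of the space of pro-$\ell$ characters, $H^*(A,\cP\otimes\cL_t)$ is concentrated in degree $0$.
\item If $e(\cP)=0$, then $\cP$ is geometrically of the form $\cL_\chi\otimes\varphi_B^*\cK$ for an abelian subvariety $B\neq 0$, a character $\chi$ and a complex $\cK$ on $A/B$.
\end{enumerate}
\end{theo}

In (2) we may take $\chi$ finite. Indeed, $\chi|_B$ is determined by $\cP$, so it is invariant under Frobenius and factors through $B(\F_q)$. It then extends to a finite character of $A$.

\begin{defi}\label{twist:d}
If $\ell\neq p$, a \textit{twist} is a continuous character $t:\pi_1(A)\to\Ql^\times$, and we set $H(\cK,t)=H^*(A,\cK\otimes\cL_t)$. If $\ell=p$, a \textit{twist} is a pair $t=(\chi,w)$, with $\chi$ a finite character and $w\in H^1(A,\Qp)$. In this case $H(\cK,t)$ is the cohomology of the complex
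$$\bigl(H^*(A,\cK\otimes\cL_\chi),\,w\cup-\bigr).$$
In both cases the twists form a group, contravariant in $A$, which contains the finite characters. We write $h^i(\cK,t)$ for the dimension of $H(\cK,t)$ in degree $i$.
\end{defi}

The graded space $H(\cK,t)$ is additive in $\cK$ and depends only on its geometric isomorphism class. Let $\sigma:A\times A\to A$ be the sum and put $\cK_1*\cK_2=\sigma_*(\cK_1\boxtimes\cK_2)$.

\begin{lemm}\label{twist:l}
Let $B\subseteq A$ be an abelian subvariety and $\chi$ a finite character of $A$.
\begin{enumerate}
\item $H(\cK_1*\cK_2,t)\simeq H(\cK_1,t)\otimes H(\cK_2,t)$.
\item $H(\cK,\chi\cdot\varphi_B^*t')\simeq H(\varphi_{B*}(\cK\otimes\cL_\chi),t')$ for every twist $t'$ of $A/B$.
\item If $\cN$ is the extension by zero of $\cL_\chi|_B$, then $H(\cN,t)=0$ unless $t|_B=\chi^{-1}|_B$.
\end{enumerate}
\end{lemm}

\begin{proof}
By the K\"unneth formulas for $\pi_1$ and $H^1$, a twist of $A\times A$ is determined by its restrictions to the two axes. Hence $\sigma^*\cL_\psi=\cL_\psi\boxtimes\cL_\psi$ for a character $\psi$, and $\sigma^*w=w\otimes 1+1\otimes w$. Statement (1) now follows from the projection and K\"unneth formulas. Statement (2) is the projection formula. For (3), a non-trivial character of $B$ has no cohomology, and multiplication by a non-zero vector is exact on the exterior algebra $H^*(B)$.
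\end{proof}

The use of convolution powers in the next proof goes back to \cite{KW15}.

\begin{prop}\label{generic:p}
Let $\cP$ be a simple pure perverse object on $A$. There is a proper system $\cS$ such that, for every twist $t$ not lying in $\cS$, the space $H(\cP,t)$ is concentrated in degree $0$ and has dimension $e(\cP)$. Moreover, $h^0(\cP,t)\geq e(\cP)$ for all $t$.
\end{prop}

\begin{proof}
Comparison with the companion shows that $H(\cP,t)$ always lies in degrees $[-g,g]$ and has Euler characteristic $e(\cP)$.

Suppose first that $e(\cP)=0$. Theorem \ref{weissauer:t}(2), applied to $\cP'$, gives $B\neq 0$ and a finite character $\chi$. Let $\cN$ and $\cN'$ be the $\ell$-adic and $\ell'$-adic extensions by zero of $\cL_\chi|_B$. On $A\times B$ we have $\cP'\boxtimes\cL_\chi\simeq\sigma^*\cP'$ geometrically. Thus $\cP'*\cN'$ is geometrically isomorphic to $\cP'\otimes H^*(B)$. It is therefore non-zero, and its constituents differ from $\cP'$ by constant objects of rank one. By \S\ref{formalism:ss}, the same holds for $\cP*\cN$ and $\cP$. So a shift of $\cP$ is geometrically a direct summand of $\cP*\cN$. By Lemma \ref{twist:l}, $H(\cP,t)=0$ unless $t|_B=\chi^{-1}|_B$.

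In general, put $\cK=\cP^{*(g+1)}$ and $\cK'=\cP'^{*(g+1)}$. By Theorem \ref{weissauer:t}(1) there is an $\ell'$-adic character $t_0$ such that $H(-,t_0)$ is concentrated in degree $0$ on $\cP'$ and on all the perverse constituents of $\cK'$. By Lemma \ref{twist:l}(1), so is $H(\cK',t_0)$. Hence for $j\neq 0$ the constituents of $\pH^j(\cK')$ have Euler characteristic zero, and so do those of $\pH^j(\cK)$. By the first case, there is a proper system $\cS$ such that
$$H(\cP,t)^{\otimes(g+1)}\simeq H(\cK,t)\simeq H(\pH^0(\cK),t)$$
for $t$ not in $\cS$. The right-hand side lies in degrees $[-g,g]$, so $H(\cP,t)$ lies in degree $0$.

Finally, let $t$ be arbitrary. Deform it by varying $w$ if $\ell=p$, and by multiplying with pro-$\ell$ characters if $\ell\neq p$. The general member of this family does not lie in $\cS$, because $\cS$ is proper. Semicontinuity gives $h^0(\cP,t)\geq e(\cP)$.
\end{proof}

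\begin{theo}\label{twist:t}
Let $\cK$ be a pure complex on $A$. For all $i$ and $m$ there is a system $\cS$ such that $h^i(\cK,t)\geq m$ if and only if $t$ lies in $\cS$.
\end{theo}

\begin{proof}
We use induction on $g$. Put $c=e(\pH^i(\cK))$. By \S\ref{formalism:ss}(b) and Proposition \ref{generic:p}, we have $h^i(\cK,t)\geq c$ for all $t$, with equality outside a proper system $\cS_0$. If $m\leq c$, take $\cS=\{(0,1)\}$.

If $m>c$, only the twists lying in $\cS_0$ matter. For $(B,\chi)\in\cS_0$, the twists which agree with $\chi$ on $B$ are those of the form $\chi\cdot\varphi_B^*t'$. By Lemma \ref{twist:l}(2) and induction, the condition $h^i\geq m$ on $t'$ is described by a system on $A/B$. Each of its pairs $(B',\chi')$ gives a pair $(\varphi_B^{-1}(B'),\chi\cdot\varphi_B^*\chi')$ on $A$. These pairs form the required system.
\end{proof}

Taking $\ell=p$ and $\cK=f_*\cM$, and using \S\ref{formalism:ss}(d), we obtain the statement needed later.

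\begin{coro}\label{reso:c}
Let $f:X\to A$ be a morphism over $\F_q$ with $X$ smooth and projective, and let $\cM$ be a pure convergent $F$-isocrystal on $X$. For all $i$ and $m$ there is a system $\cS$ such that the complex $(H^*_\crys(X,\cM\otimes f^*\cL_\chi),f^*w\cup-)$ has $i$-th cohomology of dimension at least $m$ if and only if $(\chi,w)$ lies in $\cS$.\qed
\end{coro}

\section{Isocrystals of rank one}

Here we construct a formal group which, up to one Frobenius pullback, parametrises the rank one isocrystals on an abelian variety. Its main property is Proposition \ref{periodic:p}. The idea of letting Frobenius act on an analytic space of isocrystals appears, for curves, in \cite{Del15}. We begin with two standard lemmas.

\begin{lemm}\label{coh:l}
Let $R$ be a $p$-adic ring and $Y$ a smooth proper $R/p$-scheme. Let $\cE$ be a crystal of finite type on $Y/R$ whose values on local smooth liftings are flat over $R$.
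\begin{enumerate}
\item $R\Gamma(Y/R,\cE)$ is a perfect complex, and it commutes with derived base change.
\item If $F:Y'\to Y$ is the relative Frobenius of a smooth proper $R/p$-scheme $Y'$, then the map $R\Gamma(Y/R,\cE)\to R\Gamma(Y'/R,F^*\cE)$ becomes an isomorphism after inverting $p$.
\end{enumerate}
\end{lemm}

\begin{proof}
Locally on $Y$ the cohomology is computed by a de Rham complex with $R$-flat terms, which gives base change as in \cite[\S 7]{BO78}. Modulo $p$ we get the de Rham cohomology of a coherent $R/p$-flat module on a proper scheme. This is a perfect complex, and (1) follows by completeness.

For (2) we work locally, with invertible \'etale coordinates $t_j$ on a lifting of $Y'$ and with the lifting $s_j\mapsto t_j^p$ of $F$. Then $F^*\cE=\bigoplus_a t^a\cE$, where $0\leq a_j<p$. Its de Rham complex is the direct sum of the Koszul complexes of the operators $a_j+p\nabla(s_j\partial/\partial s_j)$ on $\cE$. For $a\neq 0$ one of these operators is invertible, so the summand is acyclic. The de Rham complex of $\cE$ maps to the summand $a=0$ by multiplication by $p^r$ in degree $r$.
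\end{proof}

In degree $0$, part (2) shows that two rank one isocrystals with isomorphic Frobenius pullbacks are isomorphic.

\begin{lemm}\label{lattice:l}
A rank one isocrystal on a smooth proper geometrically connected variety $Y$ over a perfect field comes from an invertible crystal, unique up to isomorphism. The underlying line bundle is numerically trivial.
\end{lemm}

\begin{proof}
Choose a $p$-torsion-free lattice $\cE$. The local liftings of $Y$ over $\cO_E$ are regular, so the double dual of $\cE$ is invertible. It is stable under the connection and contained in $p^{-r}\cE$ for some $r$, hence it is again a crystal. An isomorphism between two invertible crystals after inverting $p$ has as divisor a multiple of the irreducible special fibre, so it can be rescaled to an isomorphism. Finally, on a lifting of any smooth proper curve mapping to $Y$, the crystal gives a line bundle with connection in characteristic $0$. Such a line bundle has degree $0$.
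\end{proof}

\begin{cons}\label{group:c}
Let $R$ be a $p$-adic ring and $A$ a projective abelian scheme over $R/p$. Since the base is affine, $A$ lifts to a formal abelian scheme $\cA$ over $R$. Let $\cA^\natural$ classify the line bundles in $\Pic^0$ endowed with an integrable connection and rigidified along the zero section. It is an extension of the dual of $\cA$ by the vector group of invariant $1$-forms, and its Lie algebra is $H^1_{\mathrm{dR}}(\cA/R)$ \cite{MM74}.

Let $N\subseteq\cA^\natural\otimes R/p$ be the closed subscheme where the $p$-curvature vanishes. By Cartier descent it is the dual of $A^{(p)}$, so it is smooth over $R/p$. We define $\fG_A$ to be the dilatation of $\cA^\natural$ along $N$ (see \cite{MRR23}). If $(x,y)$ are \'etale coordinates with $N=\{p=y=0\}$, then $(x,y/p)$ are \'etale coordinates on $\fG_A$. Thus $\fG_A$ is a smooth, separated, quasi-compact formal $R$-scheme.

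For a $p$-adic $R$-algebra $R'$, the set $\fG_A(R')$ consists of the points of $\cA^\natural(R')$ which lie in $N$ modulo $p$. These are the rigidified invertible crystals on $(A\otimes R'/p)/R'$ whose reduction modulo $p$ lies in $\Pic^0$ and has $p$-curvature zero. This description does not involve $\cA$. Therefore $\fG_A$ is a commutative group object, contravariant in $A$, and it carries a universal crystal. Its tangent vectors at the origin are extensions of the trivial crystal by itself, so after inverting $p$ its Lie algebra is $H^1_\crys(A/R)[1/p]$, functorially in $A$. Finite characters give points of $\fG_A$.
\end{cons}

By Lemma \ref{lattice:l}, if $A$ is an abelian variety over a perfect field, distinct points of $\fG_A(\cO_E)$ define distinct isocrystals. Conversely, a Frobenius pullback has $p$-curvature zero. So for every rank one isocrystal $\cL$ on $A$, the pullback of $\cL$ along the relative Frobenius $A'\to A$ is a point of $\fG_{A'}$.

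\begin{lemm}\label{isogeny:l}
Let $A$ be an abelian variety over a perfect field. The map $\End(A)\to\End(\fG_A)$, $u\mapsto u^*$, is additive. If $u$ is an \'etale isogeny, then $u^*$ is finite and faithfully flat, and the $\cO_E$-points of its kernel are finite characters.
\end{lemm}

\begin{proof}
By construction $\fG_{A\times A}=\fG_A\times\fG_A$. Restricting to the two axes we get $\sigma^*\cL=\cL\boxtimes\cL$, which gives additivity.

An \'etale isogeny $u$ lifts to an \'etale isogeny $\cA_1\to\cA$, where $\cA_1$ is another lifting of $A$. The induced map $\cA^\natural\to\cA_1^\natural$ is an isomorphism on the vector groups and an isogeny on the abelian quotients, so it is finite and faithfully flat. The inverse image of $N_1$ is $N$, because the vanishing of the $p$-curvature can be tested on an \'etale cover. Dilatations commute with flat base change, so $u^*$ is finite and faithfully flat. Finally, if $u^*\cL$ is trivial, then by \'etale descent $\cL$ comes from a character of $\ker u$.
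\end{proof}

Now let $A$ be defined over $\F_q$, and let $\pi$ be its Frobenius endomorphism. We write $G$ for the rigid generic fibre of $\fG_A$ and $\Phi$ for the endomorphism $\pi^*$ of $G$. On the Lie algebra $V=H^1_\crys(A)[1/p]$ the map $\Phi$ is the crystalline Frobenius. It is semisimple, and its eigenvalues are algebraic integers of weight $1$.

\begin{prop}\label{periodic:p}
Let $Z\subseteq G_E$ be a non-empty closed analytic subset with $\Phi(Z)\subseteq Z$. Then $Z$ contains a finite character.
\end{prop}

\begin{proof}
Enlarge $E$ so that $Z$ has an $E$-point $x$ and $\Phi$ is diagonalisable on $V_E$, with eigenvalues $\alpha_1,\dots,\alpha_{2g}$. The exponential identifies a small closed polydisc, taken in a basis of eigenvectors, with a $\Phi$-stable open subgroup $U\subseteq G_E$. The group $G(E)=\fG_A(\cO_E)$ is compact, so $U(E)$ has finite index in it. Hence there are $a\geq 0$ and $r>0$ with $\Phi^{a+r}(x)-\Phi^a(x)\in U(E)$.

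The isogeny $\pi^r-1$ is \'etale. By Lemma \ref{isogeny:l}, the map $\Psi=\Phi^r-1=(\pi^r-1)^*$ is finite. Therefore $\Psi(Z)$ is a closed analytic subset. It is stable under $\Phi$, and it meets $U$ at $\Psi(\Phi^a(x))$. Thus $\Psi(Z)\cap U$ is defined by a proper ideal $I$ of $E\langle T_1,\dots,T_{2g}\rangle$ which is stable under $T_j\mapsto\alpha_jT_j$.

By \cite[Prop.~2.1]{EK21}, such an ideal is contained in $(T_1,\dots,T_{2g})$ as soon as the $\alpha_j$ lie in $\cO_E$ and no non-constant monomial in them equals $1$. This holds because the $\alpha_j$ have weight $1$. So $0\in\Psi(Z)$, which means that $Z$ meets the kernel of $\Psi$. We conclude by Lemma \ref{isogeny:l}.
\end{proof}

\begin{rema}\label{cone:r}
One cannot expect more from Frobenius alone. Let $A$ be the square of an ordinary elliptic curve and $\cA$ its canonical lifting. The connections $d+p\omega$, with $\omega$ an invariant form on $\cA$, form a closed subgroup of $G$. It is a two-dimensional polydisc on which $\Phi$ acts by a scalar. Every cone in it is stable under $\Phi$ and contains just one finite character.
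\end{rema}

\section{Jump loci over finite fields}

In this section $X$ is a smooth projective geometrically connected variety over $\F_q$ and $f:X\to A$ is a morphism to an abelian variety. We fix a pure convergent $F$-isocrystal $\cM$ on $X$ with coefficients in $\Qp$. After a constant twist we may assume that it has weight $0$. We also fix $i$ and $m$, and put
$$\Sigma=\{\cL\in G\ :\ \dim H^i(X,\cM\otimes f^*\cL)\geq m\}.$$
Apply Lemma \ref{coh:l} to the tensor product of a $p$-torsion-free lattice of $\cM$ with the pullback of the universal crystal. We get a perfect complex $C$ on $G_E$ whose derived fibre at $\cL$ is $R\Gamma(X,\cM\otimes f^*\cL)$. Since $f$ commutes with Frobenius, we also get an isomorphism $C\simeq\Phi^*C$. Hence $\Sigma$ is a closed analytic subset and $\Phi^{-1}(\Sigma)=\Sigma$.

The next lemma is the analogue of the derivative complex theorem of \cite{GL91}. Its proof splits a filtration by weights, in the manner of \cite[\S 5.3]{Del80}.

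\begin{lemm}\label{linear:l}
Let $\chi$ be a finite character. Identify the completed local ring of $G_E$ at $\chi$ with $S=E[[V^\vee]]$ by translation and the exponential. Then $C\otimes S$ is isomorphic to the complex with terms $H^j(X,\cM\otimes f^*\cL_\chi)\otimes S$ whose differential is linear and is given at $w\in V$ by $f^*w\cup-$.
\end{lemm}

\begin{proof}
After replacing $q$ by a power, $\Phi$ fixes $\chi$. It then acts on $S$ by an automorphism which preserves $V^\vee$ and has weight $1$ there. Let $\fm$ be the maximal ideal of $S$. Represent $C\otimes S$ by a complex $(C^\bullet,d)$ of finite free $S$-modules with $d\equiv 0$ modulo $\fm$.

A quasi-isomorphism between such minimal complexes is an isomorphism of complexes. So $\Phi^*C\simeq C$ gives a $\Phi$-semilinear automorphism $\theta$ of $C^\bullet$. On $C^j/\fm C^j=H^j(X,\cM\otimes f^*\cL_\chi)$ it is the inverse of Frobenius, and so it has weight $-j$ by \S\ref{formalism:ss}(b) and (d). Hence $\theta$ has weight $a-j$ on $\fm^aC^j/\fm^{a+1}C^j$.

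Enlarge $E$ so that it contains all the eigenvalues. Let $H^j\subseteq C^j$ be the inverse limit of the parts of weight $-j$ of the finite-dimensional spaces $C^j/\fm^aC^j$. It maps isomorphically onto $C^j/\fm C^j$. Thus $C^j=H^j\otimes S$, and the part of weight $a-j$ is $H^j\otimes\mathrm{Sym}^aV^\vee$. As $d$ commutes with $\theta$, we get $d(H^j)\subseteq H^{j+1}\otimes V^\vee$. So $d$ is linear.

To compute $d$ at $w$, restrict to the $E[\epsilon]$-point defined by $w$. There the universal crystal is the extension of $\cL_\chi$ by itself with class $w$. By base change, $d$ is the connecting homomorphism of the induced extension on $X$. This is cup product with $f^*w$, up to a sign which does not affect the isomorphism class of the complex.
\end{proof}

\begin{theo}\label{finite:t}
There is a system $\cS$ such that a rank one isocrystal $\cL$ on $A$ satisfies $\dim H^i(X,\cM\otimes f^*\cL)\geq m$ if and only if it lies in $\cS$. If $\cM$ is trivial, the same holds with the same $\cS$ for rank one lisse $\Ql$-sheaves on $A_{\overline{\F}_p}$, for every $\ell\neq p$.
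\end{theo}

\begin{proof}
Let $\cS$ be the system of Corollary \ref{reso:c}. We may assume that all its pairs are defined over $\F_q$. By Lemma \ref{coh:l}(2), both conditions on $\cL$ are unchanged when $\cL$ is replaced by $\pi^*\cL$. So it suffices to treat the points of $G$.

Let $\Sigma'\subseteq G_E$ be the set of points lying in $\cS$. It is a finite union of fibres of the restriction homomorphisms from $\fG_A$ to the groups $\fG_B$. Hence it is a closed analytic subset, and $\Phi^{-1}(\Sigma')=\Sigma'$.

Let $\chi$ be a finite character. In exponential coordinates at $\chi$, the germ of $\Sigma'$ is the union of the kernels of $V\to H^1_\crys(B)[1/p]$, taken over the pairs $(B,\psi)\in\cS$ with $\psi|_B=\chi|_B$. By Lemma \ref{linear:l} and Corollary \ref{reso:c}, the inverse image of $\Sigma$ in $\Spec S$ has the same description. Completion is faithfully flat, so $\Sigma$ and $\Sigma'$ have the same germ at $\chi$.

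Let $Z$ be the union of the irreducible components of $\Sigma$ which are not contained in $\Sigma'$. The set $\Sigma\setminus\Sigma'$ is Zariski dense in $Z$ and stable under $\Phi$, so $\Phi(Z)\subseteq Z$. Suppose that $Z$ is not empty. By Proposition \ref{periodic:p}, one of its components passes through a finite character. Near that point the component is contained in $\Sigma'$. Being irreducible, it is then entirely contained in $\Sigma'$ \cite[\S 2.2]{Con99}, a contradiction. Thus $\Sigma\subseteq\Sigma'$. The same argument with the roles exchanged gives $\Sigma=\Sigma'$.

Finally, let $\cM$ be trivial and $\ell\neq p$. By Theorem \ref{twist:t} the $\ell$-adic jump locus is described by some system. By \S\ref{formalism:ss}, the Betti numbers of $f^*\cL_\chi$ do not depend on the cohomology theory when $\chi$ is finite. So the same finite characters lie in this system and in $\cS$, and Lemma \ref{system:l} applies.
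\end{proof}

We now consider all the rank one isocrystals on $X$. Let $F$ be the $q$-Frobenius of $X$.

\begin{theo}\label{all:t}
Let $f:X\to A=\Alb_X$ be an Albanese morphism. There are finitely many finite characters $\rho_j$ of $X$ and abelian subvarieties $B_j$ of $A_{\overline{\F}_p}$ with the following property. A rank one isocrystal $\cN$ on $X$ satisfies $\dim H^i(X,\cN)\geq m$ if and only if $F^{a*}\cN\simeq\cL_{\rho_j}\otimes f^*\cL$ for some $a\geq 0$, some $j$, and some rank one isocrystal $\cL$ on $A$ which is trivial on $B_j$.
\end{theo}

\begin{proof}
By Lemma \ref{lattice:l} we view $\cN$ as an invertible crystal over $\cO_E$. The crystals $F^{a*}\cN$ fall into finitely many classes modulo $p^2$. Indeed, modulo a uniformiser they are numerically trivial line bundles with connection over a finite field, and the successive liftings are governed by the finite group $H^1_{\mathrm{dR}}$. So for some $a\geq 0$ and $r>0$ the crystal $F^{(a+r)*}\cN\otimes F^{a*}\cN^{-1}$ is trivial modulo $p^2$. It is then of the form $\exp(p^2w)$ with $w\in H^1_\crys(X/W)\otimes\cO_E$.

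Since $f^*$ is an isomorphism on $H^1_\crys$ \cite[II.3.11.2]{Ill79}, this crystal is the pullback of a point of $G$. By Lemma \ref{isogeny:l}, that point can be written as $(\Phi^r-1)(\cL)$. Then $F^{a*}\cN\otimes f^*\cL^{-1}$ is fixed by $F^{r*}$. It therefore underlies a unit-root $F^r$-crystal, and comes from a character of the arithmetic fundamental group \cite{Cre87}. By \cite{KL81}, the restriction $\rho$ of this character to $\pi_1(X)$ is finite, and the finite characters of $X$ form finitely many classes modulo those of $A$.

Thus $F^{a*}\cN\simeq\cL_\rho\otimes f^*\cL$, where $\rho$ can be taken in a finite set which does not depend on $\cN$. The Betti numbers of $\cN$ and $F^{a*}\cN$ agree by Lemma \ref{coh:l}. It remains to apply Theorem \ref{finite:t} to each $\cM=\cL_\rho$, over a suitable extension of $\F_q$, and to absorb the characters of the resulting systems into $\rho$.
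\end{proof}

\section{Jump loci over algebraically closed fields}

Let $k$ be algebraically closed and let $f:X\to A$ be as in Theorem \ref{i-main:t}. We reduce to finite fields in two steps. We first produce the system by specialising characters, and then we specialise isocrystals.

Choose a model $X_T\to A_T$ of $f$ over $T=\Spec R_0$, where $R_0\subseteq k$ is a smooth algebra over a finite field, $X_T$ is smooth and projective, and $A_T$ is a projective abelian scheme. After shrinking $T$ we may assume that $A_T$ has constant $p$-rank. For every geometric point $s$ of $T$, the specialisation map $\pi_1(A)\to\pi_1(A_s)$ is then an isomorphism. By smooth and proper base change, corresponding $\ell$-adic characters have the same Betti numbers on $X$ and on $X_s$.

\begin{lemm}\label{spread:l}
For all $i$ and $m$ there is a system $\cS$ on $A$ such that, for every $\ell\neq p$, an $\ell$-adic character $t$ satisfies $\dim H^i(X,f^*\cL_t)\geq m$ if and only if it lies in $\cS$.
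\end{lemm}

\begin{proof}
Fix $s\in T(\overline{\F}_p)$ and identify $\pi_1(A)$ with $\pi_1(A_s)$. Theorem \ref{finite:t} gives a system $\cS_s$ on $A_s$, from which we remove the redundant pairs. It suffices to show that for each $(B,\chi)\in\cS_s$ there is an abelian subvariety $\widetilde B\subseteq A$ with $\pi_1(\widetilde B)=\pi_1(B)$.

Let $\kappa$ be the function field of $T$. Its Galois group preserves the set of finite characters in the jump locus. By Lemma \ref{system:l}, the cosets defined by the pairs of $\cS_s$ are precisely the maximal cosets of divisible groups contained in this set. So the Galois group permutes them, and after a finite extension of $\kappa$ it preserves $V_\ell B$.

By the theorem of Tate, Zarhin and Mori (see \cite{Zar14}), the Galois module $V_\ell A$ is semisimple with commutant $\End(A_\kappa)\otimes\Q_\ell$. Hence $V_\ell B$ is the image of an element $\epsilon$ of this algebra. Let $I$ be the kernel of $\End(A_\kappa)\to\Hom(A_s,A_s/B)$. Since $\Hom(A_s,A_s/B)\otimes\Q_\ell$ acts faithfully on Tate modules, $\epsilon$ lies in $I\otimes\Q_\ell$. Therefore $B=\sum_{u\in I}u(A_s)$. Put $\widetilde B=\sum_{u\in I}u(A)$. Both $\pi_1(B)$ and $\pi_1(\widetilde B)$ are the saturation of $\sum_{u\in I}u(\pi_1(A))$, so they are equal.
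\end{proof}

\begin{theo}\label{main:t}
Let $\cS$ be the system of Lemma \ref{spread:l}. A rank one isocrystal $\cL$ on $A$ satisfies $\dim H^i(X,f^*\cL)\geq m$ if and only if it lies in $\cS$.
\end{theo}

\begin{proof}
The relative Frobenius morphisms $X'\to X$ and $A'\to A$ identify fundamental groups, abelian subvarieties and $\ell$-adic cohomology. By Lemma \ref{coh:l}(2) we may replace $\cL$ by its pullback to $A'$. So we assume that $\cL\in\fG_A(\cO_E)$.

After enlarging $R_0$, the pairs of $\cS$ extend to abelian subschemes of $A_T$ and to characters of its fundamental group which are trivial on the zero section. For every $s\in T(\overline{\F}_p)$, the specialised system describes the finite characters in the jump locus of $X_s\to A_s$. By Lemma \ref{system:l} and Theorem \ref{finite:t}, it also describes the rank one isocrystals with coefficients in $\Qp$.

Let $R$ be a smooth $p$-adic lifting of $R_0$, and lift $R_0\subseteq k$ to a map $R\to W(k)$. Let $\zeta\in E$ be a root of unity whose powers include the values of the characters in $\cS$. The isocrystal $\cL$ is given by an $R$-algebra map $y:R'\to\cO_E$, where $\Spf R'$ is an affine open of $\fG_{A_T}\otimes_{\Z_p}\Z_p[\zeta]$. Put $R''=R'/\ker y$. On the integral scheme $\Spec R''[1/p]$, the dimension of $H^i$ is a constructible function by Lemma \ref{coh:l}(1), and lying in $\cS$ is a closed condition. So there is a non-zero $h\in R''$ such that, wherever $ph\neq 0$, this dimension and the truth of this condition are the same as at $y$.

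It is enough to find a $\Z_p[\zeta]$-algebra map $z:R''\to\overline{\Z}_p$ with $z(h)\neq 0$ which sends $R$ into the Witt vectors of a finite field. Indeed, modulo $p$ such a $z$ lies over a point $s\in T(\overline{\F}_p)$. It is therefore a rank one isocrystal on $A_s$ with coefficients in $\Qp$, for which the theorem is known.

Choose $r$ such that $y(h)$ divides $p^r$. Let $R_1$ be the quotient of $R''\langle v\rangle/(hv-p^r)$ by its $p$-power torsion. The map $y$ extends to $R_1$, so $\Spec R_1/p$ dominates $T$. Choose a closed point $s$ in an open subset of $T$ over which $\Spec R_1/p$ is flat and surjective. Lift $s$ to a surjection $R\to W(k(s))$ with kernel $J$. Near $s$, the ideal $J$ is generated by elements $x_1,\dots,x_d$ which form a regular system of parameters of $T$. By flatness, $(p,x_1,\dots,x_d)$ is a regular sequence in the local rings of $R_1$ above $s$. Reordering it, we see that the non-zero ring $R_1/JR_1$ has no $p$-torsion. Its generic fibre is then a non-zero affinoid algebra, and any closed point of it gives the required $z$.
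\end{proof}

We close with generic vanishing, where convergent isocrystals of higher rank can be included as well.

\begin{coro}\label{gv:c}
Put $n=\dim X$ and $\delta=\dim(X\times_AX)-n$, and let $\cS$ be the system attached to $i$ and to some $m\geq 1$.
\begin{enumerate}
\item Every $(B,\chi)\in\cS$ satisfies $\dim B\geq|i-n|-\delta$.
\item Let $m=1$ and let $\cN$ be a convergent isocrystal on $A$. Suppose that for no $(B,\chi)\in\cS$ the restriction $\cN|_B\otimes\overline K$ has $\cL_\chi|_B$ as a subquotient. Then $H^i(X,f^*\cN)=0$.
\end{enumerate}
\end{coro}

\begin{proof}
For (1) we may specialise to a finite field without changing $\delta$, and we use $\ell$-adic cohomology. Put $b=\dim B$. The complex $f_*\Ql[n]$ has perverse amplitude $[-\delta,\delta]$. By \cite[4.2.4]{BBD82}, the complex $\varphi_{B*}(f_*\Ql[n]\otimes\cL_\chi)$ has perverse amplitude $[-\delta-b,\delta+b]$. By Theorem \ref{weissauer:t}(1) there is a character $t'$ of $A/B$ for which its twisted cohomology lies in the same range. The character $\chi\cdot\varphi_B^*t'$ lies in $\cS$, so its $H^i$ on $X$ does not vanish. Hence $|i-n|\leq\delta+b$.

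For (2), D'Addezio proved that the Tannaka group of the category of convergent isocrystals on $A$ is commutative \cite[Prop.~4.1]{DAd23}. So after a finite extension of the coefficients, $\cN$ is an iterated extension of rank one isocrystals. By assumption none of them lies in $\cS$, and Theorem \ref{main:t} gives the vanishing.
\end{proof}

\begin{thebibliography}{MRR23}

\bibitem[Abe18]{Abe18} T. Abe, \textit{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[AC18]{AC18} T. Abe and D. Caro, \textit{Theory of weights in $p$-adic cohomology}, Amer. J. Math. \textbf{140} (2018).

\bibitem[AE19]{AE19} T. Abe and H. Esnault, \textit{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein and P. Deligne, \textit{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

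\bibitem[Bea92]{Bea92} A. Beauville, \textit{Annulation du $H^1$ pour les fibr\'es en droites plats}, Lecture Notes in Math. \textbf{1507} (1992).

\bibitem[BO78]{BO78} P. Berthelot and A. Ogus, \textit{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[Con99]{Con99} B. Conrad, \textit{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[Cre87]{Cre87} R. Crew, \textit{$F$-isocrystals and $p$-adic representations}, Proc. Sympos. Pure Math. \textbf{46} (1987).

\bibitem[D'Ad23]{DAd23} M. D'Addezio, \textit{Slopes of $F$-isocrystals over abelian varieties}, Doc. Math. \textbf{28} (2023).

\bibitem[Del80]{Del80} P. Deligne, \textit{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Del15]{Del15} P. Deligne, \textit{Comptage de faisceaux $l$-adiques}, Ast\'erisque \textbf{369} (2015).

\bibitem[EK21]{EK21} H. Esnault and M. Kerz, \textit{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. \textbf{27} (2021); arXiv:1908.08291.

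\bibitem[Fil18]{Fil18} S. Filipazzi, \textit{Generic vanishing fails for surfaces in positive characteristic}, Boll. Unione Mat. Ital. \textbf{11} (2018).

\bibitem[GL91]{GL91} M. Green and R. Lazarsfeld, \textit{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Ill79]{Ill79} L. Illusie, \textit{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{12} (1979).

\bibitem[KL81]{KL81} N. Katz and S. Lang, \textit{Finiteness theorems in geometric classfield theory}, Enseign. Math. \textbf{27} (1981).

\bibitem[KW15]{KW15} T. Kr\"amer and R. Weissauer, \textit{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[Laz23]{Laz23} C. Lazda, \textit{Rigidification of arithmetic $\mathscr{D}$-modules and an overconvergent Riemann--Hilbert correspondence}, arXiv:2304.07181.

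\bibitem[Li26]{Li26} N. Li, \textit{Mixed weight formal linearity and $\ell$-adic cohomology jump loci}, arXiv:2611.37184.

\bibitem[MM74]{MM74} B. Mazur and W. Messing, \textit{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. \textbf{370} (1974).

\bibitem[MRR23]{MRR23} A. Mayeux, T. Richarz and M. Romagny, \textit{N\'eron blowups and low-degree cohomological applications}, Algebr. Geom. \textbf{10} (2023).

\bibitem[Neu54]{Neu54} B. H. Neumann, \textit{Groups covered by finitely many cosets}, Publ. Math. Debrecen \textbf{3} (1954).

\bibitem[Ogu90]{Ogu90} A. Ogus, \textit{The convergent topos in characteristic $p$}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem[PR04]{PR04} R. Pink and D. Roessler, \textit{A conjecture of Beauville and Catanese revisited}, Math. Ann. \textbf{330} (2004).

\bibitem[RS26]{RS26} A. Roy Choudhury and K. V. Shuddhodan, \textit{Artin vanishing along the $\ell$-adic tower of an abelian variety}, arXiv:2609.35404.

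\bibitem[Sch15]{Sch15} C. Schnell, \textit{Holonomic $\mathscr{D}$-modules on abelian varieties}, Publ. Math. IH\'ES \textbf{121} (2015).

\bibitem[Sim93]{Sim93} C. Simpson, \textit{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{26} (1993).

\bibitem[Wei16]{Wei16} R. Weissauer, \textit{Vanishing theorems for constructible sheaves on abelian varieties over finite fields}, Math. Ann. \textbf{365} (2016); numbering as in arXiv:1407.0844.

\bibitem[Zar14]{Zar14} Yu. Zarhin, \textit{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. \textbf{12} (2014).

\end{thebibliography}

\end{document}
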